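\documentclass[10pt]{amsart}
\usepackage{geometry,amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title[Regularity of Brownian martingale transport]{Regularity in the Monge transport problem for Brownian martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In dimension $d\ge2$, the cheapest way to carry one density to another by stopping Brownian motion, for the cost $|x-y|$, is known to be the hitting time of a measurable barrier. We prove that, for continuous densities, this barrier is bounded by a hypersurface near almost every stopping point, and that the conditional stopping laws are $(d-1)$-rectifiable. The dual potential belongs to $W^{2,p}_{\rm loc}$, for all $p<\infty$, on an open set of full measure. It solves a nonlocal Poisson equation, which takes the place of the Monge--Amp\`ere equation. These results hold for a class of costs that satisfy a uniform stochastic twist condition, with no geometric assumption on the supports.
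\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ and $\nu$ be compactly supported probability measures on $\R^d$, $d\ge 2$, in subharmonic order. This is written $\mu\prec_{SH}\nu$ and means that $\int w\,d\mu\le\int w\,d\nu$ for all subharmonic $w$. Brownian motion started from $\mu$ can then be stopped so as to have law $\nu$. The {\it Brownian martingale transport problem} asks for the cheapest way to do so:
\begin{equation}\label{primal}
\mathcal P_c(\mu,\nu)=\inf_\tau\big\{\E[c(B_0,B_\tau)];\ B_0\sim\mu,\ B_\tau\sim\nu\big\}.
\end{equation}
Stopping times may be randomized, and are bounded by the exit time $\tau_O$ of an open ball $O$ containing both supports. The choice of $O$ is irrelevant, since admissible paths stay in the convex hull of $\supp\nu$.

In deterministic optimal transport, existence and uniqueness were followed by a regularity theory based on the Monge--Amp\`ere equation. Regularity everywhere requires convexity assumptions and the Ma--Trudinger--Wang condition \cite{Caf92,MTW,Loeper}. Without them, the potential is still regular outside a closed null set, by results of Figalli--Kim \cite{FK}, De Philippis--Figalli \cite{DF} and Chen--Figalli \cite{CF}. For one-step martingale transport with the distance cost, Ghoussoub, Kim and Lim \cite{GKL} gave conditions under which the mass at a point is sent to a set of dimension at most $d-1$.

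Problem \eqref{primal} belongs to the theory of optimal Skorokhod embeddings \cite{BCH}. It was solved in general dimensions by Ghoussoub, Kim and Palmer \cite{GKP}; see \cite{GKLr} for radial marginals and \cite{GKP2} for more general processes. They proved the duality formula \cite[Theorem 2.1]{GKP}
\begin{equation}\label{dual}
\mathcal P_c(\mu,\nu)=\sup_{\psi\in C(\overline O)}\Big\{\int\psi\,d\nu-\int J_\psi(x,x)\,\mu(dx)\Big\},\qquad
J_\psi(x,y)=\sup_{\tau}\E_y\big[\psi(B_\tau)-c(x,B_\tau)\big],
\end{equation}
where $\E_y$ refers to Brownian motion started at $y$. For suitable costs they found a maximizer among semi-superharmonic functions. Given such a $\psi$, set
\begin{equation}\label{defu}
u(x,y)=J_\psi(x,y)-\psi(y)+c(x,y)\ge0,\qquad R_x=\{u(x,\cdot)=0\},\qquad U_x=\{u(x,\cdot)>0\}.
\end{equation}
Under a {\it stochastic twist condition}, the unique optimizer stops the particle from $x$ when it enters the barrier $R_x$. For $c(x,y)=|x-y|$ and continuous densities, the common mass stays in place and the rest is stopped by a measurable barrier \cite[Theorem 7.2]{GKP}.

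These results do not describe the barrier. They leave open whether particles stop on a surface, on a fractal, or on a set of positive volume. To our knowledge, no regularity theorem is available for \eqref{primal} with such costs. The purpose of this paper is to prove one.

\begin{theorem*}[see Theorem \ref{thm:distance}]
Let $c(x,y)=|x-y|$, and let $\mu\prec_{SH}\nu$ be distinct measures with continuous densities. Remove their common mass and renormalize. Then there is a dual maximizer $\psi$ such that the optimal plan $\pi=\pi_x(dy)\mu(dx)$ is obtained by stopping on $R_x$, and the following hold.
\begin{enumerate}
\item On an open set of full $\nu$-measure, $\Delta\psi$ is locally bounded, and hence $\psi\in W^{2,p}_{\rm loc}$ for all $p<\infty$. Moreover, $\Delta\psi$ is continuous at $\nu$-a.e.\ point.
\item Near $\pi$-a.e.\ point, the free boundaries $\partial U_x$ are Reifenberg flat with arbitrarily small constant. In particular they are bi-H\"older hypersurfaces there.
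\item For $\mu$-a.e.\ $x$, the law $\pi_x$ is carried by countably many Lipschitz hypersurfaces and is absolutely continuous with respect to $\HH^{d-1}$.
\end{enumerate}
\end{theorem*}

We also identify the equation that replaces the Monge--Amp\`ere equation. Let $f,g$ be the densities of $\mu,\nu$, and let $\Sigma_y$ be the boundary of $\{x;\ u(x,y)>0\}$. Then, for $\nu$-a.e.\ $y$,
\begin{equation}\label{jacobian}
g(y)=\int_{\Sigma_y}\big(\Delta_yc(x,y)-\Delta\psi(y)\big)_+\,K(x,y)\,f(x)\,\HH^{d-1}(dx).
\end{equation}
Here $K(x,y)$ is the boundary value at $y$ of the quotient of the Green function of $U_x$, with pole $x$, by $|\nabla_xu(x,\cdot)|$. The Hessian of $\psi$ appears explicitly only through its trace, while $K$ and $\Sigma_y$ depend on $\psi$ nonlocally.

The only structural property of the cost that we use is a uniform version of the stochastic twist condition of \cite{GKP}: locally, there are a direction $e$ and a constant $\kappa>0$ such that
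\[
\E_y\big[e\cdot\nabla_xc(x,y)-e\cdot\nabla_xc(x,B_\tau)\big]\ge\kappa\,\E_y[\tau]\qquad\hbox{for all }\tau.
\]
Our general results, Theorems \ref{thm:potential} and \ref{thm:barrier}, therefore also cover the separable costs of \cite{GKP}, as well as the maximization of $\E|B_0-B_\tau|$ when the supports are disjoint.

Each function $u(x,\cdot)$ solves an obstacle problem with right-hand side $\Delta_yc-\Delta\psi$. At the outset this is only a measure, with no known sign, so the usual free boundary theory does not apply. All information on it must come from the marginal constraint. When $x$ moves along a twist direction, the sets $U_x$ locally increase as in a Hele-Shaw flow, and their boundaries sweep out the measure $\Delta_yc-\Delta\psi$. A boundary Harnack principle compares this measure with the mass that the particles deposit. The comparison is available only for those $x$ for which the right-hand side is positive, but we show that the other $x$ contribute nothing where $\Delta\psi$ is close to its upper limit. This yields continuity of $\Delta\psi$ and equation \eqref{jacobian} at the same time. Rectifiability then follows from the convergence of the martingale $D^2_yJ_\psi(x,B_t)$.

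Several tools are borrowed. We use Caffarelli's theory of the obstacle problem \cite{Caf77,Caf98}, and his device for comparing derivatives of the solution by the maximum principle \cite{Caf78,Caf98}. Reifenberg flatness for a {\it given} continuous right-hand side is due to Blank \cite{Blank}. Monotone families of obstacle problems are used for Hele-Shaw flows in \cite{CJK,CKM}, and Brownian transport with time-dependent costs is related to the Stefan problem in \cite{KK}. The argument of Section \ref{sec:barrier} is modelled on local Fatou theorems for harmonic functions, as in \cite{JK}.

\begin{remark}
For a continuous right-hand side, a flat free boundary need not be a Lipschitz graph \cite{Blank}, so (2) is the conclusion one can expect from continuous densities. We do not prove that smoother densities give a smoother barrier. That question remains open.
\end{remark}

The paper is organized as follows. Section \ref{sec:dual} constructs the dual potential, and Section \ref{sec:twist} introduces the uniform twist condition. Section \ref{sec:thick} proves flatness and a boundary Harnack principle at thick points of the barrier. Section \ref{sec:potential} establishes the regularity of $\psi$ and equation \eqref{jacobian}, and Section \ref{sec:barrier} the regularity of the barrier. The distance cost is treated in Section \ref{sec:distance}.

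\section{A dual potential and its contact sets}\label{sec:dual}

We normalize Brownian motion to have generator $\Delta$, which does not affect \eqref{primal}. Balls are denoted by $V_r(y)$, and $V_r=V_r(0)$. The letters $C$ and $\gamma$ stand for positive constants that may change from line to line. In inequalities between measures, a function stands for the measure with that density. We assume the following until the end of Section \ref{sec:barrier}.
\begin{itemize}
\item[\bf (A1)] The measures $\mu\prec_{SH}\nu$ have compact support in $O$. Their densities $f,g$ are bounded and continuous a.e., and $fg=0$.
\item[\bf (A2)] The cost $c$ is locally Lipschitz on $\R^d\times\R^d$ and smooth off the diagonal. Either $\Delta_yc$ is locally bounded below as a distribution, or $\supp\mu\cap\supp\nu=\emptyset$.
\end{itemize}
Put $\ell=\Delta_yc$ and $X=\supp\mu$. Let $Y$ be the set of points where $g$ is continuous and positive. Then $\nu(Y)=1$ and $Y\cap X=\emptyset$. In the same way, $\mu(\supp\nu)=0$.

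The attainment theorem of \cite{GKP} does not cover the distance cost when the supports touch, so we begin with a variant of it.

\begin{theorem}\label{thm:dual}
There is a bounded lower semicontinuous function $\psi$ on $\overline O$ such that:
\begin{enumerate}
\item $t\mapsto\psi(B_t)$ is a.s.\ continuous for every starting point, and near each point of $O\setminus X$ the function $\psi$ is the sum of a superharmonic function and a smooth one;
\item $\mathcal P_c(\mu,\nu)=\int\psi\,d\nu-\int J_\psi(x,x)\,\mu(dx)$;
\item for $\mu$-a.e.\ $x$, the function $u(x,\cdot)$ is bounded away from zero near $x$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $\Delta_yc$ is bounded below. Adding the same multiple of $|y|^2$ to $c$ and $\psi$, we may assume that $c(x,\cdot)$ is subharmonic. Take a maximizing sequence $\psi_k$ in \eqref{dual} for a ball $O'\supset\overline O$. Subtracting from $\psi_k$ its least superharmonic majorant subtracts the same function from $J_{\psi_k}$ \cite[Proposition 4.6]{GKP}, and so does not decrease the dual value. We may thus assume that $\psi_k\le0$, with equality on $\partial O'$.

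The functions $J_{\psi_k}$ are then uniformly bounded, superharmonic in $y$, and uniformly Lipschitz in $x$. Along a subsequence, $J_{\psi_k}(x,\cdot)$ converges in $L^1(O')$, for every $x\in X$, to a superharmonic function $\hat J(x,\cdot)$, and $\hat J$ is Lipschitz in $x$. The mean value inequality gives $\liminf J_{\psi_k}(x,x)\ge\hat J(x,x)$. Define
\[
\hat\psi(y)=\min_{x\in X}\{\hat J(x,y)+c(x,y)\}.
\]
This is a uniform limit of minima over finite subsets of $X$. It follows that $\hat\psi$ is lower semicontinuous and satisfies (1), because bounded superharmonic functions are continuous along Brownian paths. It also follows that $\limsup\int\psi_k\,d\nu\le\int\hat\psi\,d\nu$. Hence
\begin{equation}\label{hat}
\hat\psi\le\hat J(x,\cdot)+c(x,\cdot)\quad(x\in X),\qquad \int\hat\psi\,d\nu-\int\hat J(x,x)\,\mu(dx)\ge\mathcal P_c(\mu,\nu).
\end{equation}

If instead the supports are disjoint, apply this construction to a smooth cost that equals $c$ outside a small neighborhood of the diagonal. Then subtract from $\hat\psi$ a smooth nonnegative function that is large near $X$ and zero on $\supp\nu$. This gives \eqref{hat} again.

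Now let $\psi=\hat\psi-\zeta$, where $\zeta\ge0$ is smooth with zero set $\supp\nu$. Then $J_\psi\le\hat J$ on $X\times\overline O$. Let $\tau^*$ be optimal in \eqref{primal}. We have
\[
\mathcal P_c(\mu,\nu)=\int\psi\,d\nu-\E[\psi(B_{\tau^*})-c(B_0,B_{\tau^*})]\ge\int\psi\,d\nu-\int J_\psi(x,x)\,d\mu\ge\int\psi\,d\nu-\int\hat J(x,x)\,d\mu,
\]
so by \eqref{hat} equality holds throughout. This proves (2). It also shows that, for $\mu$-a.e.\ $x$, the time $\tau^*$ attains $J_\psi(x,x)$ and $J_\psi(x,x)=\hat J(x,x)$.

Take such an $x$, and a closed ball centered at $x$ that misses $\supp\nu$. The particle leaves this ball before $\tau^*$, so the superharmonic function $J_\psi(x,\cdot)$ has the mean value property on it and is harmonic inside. The minimum principle then gives $J_\psi(x,\cdot)=\hat J(x,\cdot)$ in the ball. Thus $u(x,\cdot)\ge\zeta>0$ there.
\end{proof}

We fix this $\psi$, and write $J_x=J_\psi(x,\cdot)$ and $u_x=u(x,\cdot)$. Both are Lipschitz in $x$, uniformly in $y$. Let
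\[
\tau_x=\inf\{t\ge0;\ B_t\in R_x\}.
\]
We use standard facts from optimal stopping and potential theory \cite{Shiryaev,Doob}. The function $J_x$ is superharmonic, the time $\tau_x$ attains $J_x(y)$ for every $y$, and every optimal time stops in $R_x$. The process $J_x(B_{t\wedge\tau_x})$ is a martingale, and the measure
\[
m_x=-\Delta J_x\ge0
\]
is carried by $R_x$. On $O\setminus X$,
\[
\phi=\Delta\psi
\]
is a Radon measure that is locally bounded above, and $\Delta u_x=\ell(x,\cdot)-\phi-m_x$. At every point of this set, $u_x$ is the limit of its averages over small balls.

Let $\Phi$ be the fundamental solution of $-\Delta$. For $y\ne x$ define
\[
T_x(y)=\E_y[\tau_x],\quad G_x(y)=\Phi(y-x)-\E_y[\Phi(B_{\tau_x}-x)],\quad v_x(y)=\nabla_xc(x,y)-\E_y[\nabla_xc(x,B_{\tau_x})].
\]
These are well defined because points are polar, and they vanish on $R_x$. The function $x'\mapsto u(x',y)$ is touched from below at $x$ by the payoff of $\tau_x$. Hence $v_x(y)=\nabla_xu(x,y)$ wherever the gradient exists, and the same holds for directional derivatives. We put $\pi_x=\Delta G_x$ away from $x$. If $x\in U_x$, Hunt's switching identity \cite{PS} shows that $G_x$ is the occupation density of Brownian motion from $x$ up to $\tau_x$, and that $\pi_x$ is the law of $B_{\tau_x}$ on $O$.

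We do not yet know that $U_x$ is open, so we interpret differential inequalities in it probabilistically. Let $W$ be a bounded Borel function and $h$ a bounded continuous function on an open set $D$. We say that {\it $\Delta W\ge h$ in $U_x\cap D$} if
\[
W(y)\le\E_y\Big[W(B_\sigma)-\int_0^\sigma h(B_t)\,dt\Big],\qquad\sigma=\tau_x\wedge\tau_V,
\]
for all balls $V\Subset D$ and all $y\in V$. In this sense, in $U_x$ and away from $x$,
\[
\Delta G_x=0,\qquad\Delta v_x=\nabla_x\ell,\qquad\Delta u_x\ge\ell-h\ \hbox{ wherever $\phi\le h$ with $h$ smooth}.
\]
The second part of the next lemma is a form of Caffarelli's lemma \cite{Caf98}.

\begin{lemma}\label{lem:max}
Suppose that $W$ vanishes on $R_x\cap D$.
\begin{enumerate}
\item If $\Delta W\ge-h$ in $U_x\cap D$, with $h\ge0$, then $\Delta W_+\ge-h$ in $D$ as distributions. Moreover, $W_+(y)\le\fint_{V_r(y)}W_++r^2\sup h$ whenever $V_r(y)\subset D$.
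\item There is $\gamma_d>0$ with the following property. If $D=V_r(y_0)$, if $\Delta W\ge\lambda>0$ in $U_x\cap D$, and if $\fint_DW_+\le\gamma_d\lambda r^2$, then $W\le0$ in $V_{r/4}(y_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $W(B_{\tau_x})=0$, we have $W_+(y)\le\E_y[W_+(B_{\tau_V})+\int_0^{\tau_V}h(B_t)\,dt]$. This gives (1).

For (2), suppose that $W(y)>0$ with $y\in V_{r/4}(y_0)$, and take $V=V_{r/4}(y)$. Then
\[
0<\E_y\big[W(B_\sigma)-\lambda|B_\sigma-y|^2/(2d)\big].
\]
So $W(z)>\lambda r^2/(32d)$ at some $z\in\partial V$. Apply (1) on $V_{r/4}(z)$ with $h=0$.
\end{proof}

Applying (1) to $u_x$ gives, on open subsets of $O\setminus X$ that avoid $x$,
\begin{equation}\label{mbound}
\phi\le a\quad\Longrightarrow\quad m_x\le\max\{\ell(x,\cdot),a\}-\phi\qquad(a\in\R).
\end{equation}

\section{A uniform stochastic twist condition}\label{sec:twist}

We now state our condition on the cost and derive its first consequences. We write $\partial_e=e\cdot\nabla_x$.

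\begin{definition}
A unit vector $e$ is a twist direction at $(x_0,y_0)$ if there is $\kappa>0$ such that
\begin{equation}\label{UT}
\E_y\big[\partial_ec(x,y)-\partial_ec(x,B_\tau)\big]\ge\kappa\,\E_y[\tau]
\end{equation}
for all $(x,y)$ near $(x_0,y_0)$ and all $\tau\le\tau_O$. The cost satisfies {\bf (UT)} if every point of $O\times O$ off the diagonal has a twist direction.
\end{definition}

Here are two classes of examples.
\begin{itemize}
\item The costs $\pm|x-y|$ satisfy (UT); see Section \ref{sec:distance}.
\item By It\^o's formula, a smooth cost satisfies (UT) if for each $x$ there is an $e$ with $\partial_e\ell(x,\cdot)<0$ on $\overline O$. This includes $c=a(x)b(y)$ with $\nabla a\ne0$ and $\Delta b\ne0$.
\end{itemize}

We assume (UT) from now on. Recall that $\E_y[B_\tau]=y$ and $\E_y|B_\tau-y|^2=2d\,\E_y[\tau]$. The function $\nabla_xc(x,\cdot)$ is bounded, and $\Phi(\cdot-x)$ is bounded below. Taylor expansion at $y$ therefore gives, locally uniformly off the diagonal,
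\begin{equation}\label{taylor}
\big|\E_y[\nabla_xc(x,y)-\nabla_xc(x,B_\tau)]\big|\le C\,\E_y[\tau],\qquad 0\le G_x\le CT_x.
\end{equation}
In particular, every direction close to a twist direction is again one, with constant $\kappa/2$. Where \eqref{UT} holds, we set $q_x=e\cdot v_x$ and obtain
\begin{equation}\label{comparable}
q_x\ge\kappa T_x,\qquad G_x+|v_x|\le Cq_x,\qquad\partial_e\ell\le-\kappa.
\end{equation}
The last inequality comes from exit times of small balls. Finally, let $\tau$ be any time that attains $J_x(y)$. Using it as a competitor at $x+se$ and integrating \eqref{UT} along the segment gives
\begin{equation}\label{monotone}
u(x+se,y)\ge u(x,y)+\kappa s\,\E_y[\tau]\qquad(s>0\hbox{ small}).
\end{equation}

Call $x$ {\it stable} if $G_{x'}\to G_x$ and $v_{x'}\to v_x$ in $L^1_{\rm loc}(O\setminus\{x\})$ as $x'\to x$. The uniqueness part of the next theorem is \cite[Theorem 6.1]{GKP} under slightly different hypotheses. We include it because the same argument gives stability.

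\begin{theorem}\label{thm:unique}
The unique optimizer of \eqref{primal} is $\tau_{B_0}$, and $\mu$-a.e.\ $x$ is stable.
\end{theorem}

\begin{proof}
By the theorems of Rademacher and Fubini, $\mu$-a.e.\ $x$ satisfies Theorem \ref{thm:dual}(3) and is a point of differentiability of $J_\psi(\cdot,y)$ for a.e.\ $y$. Fix such an $x$ and such a $y\ne x$. Since $J_{x+h}$ is superharmonic,
\[
0\le\E_y[u(x+h,B_{\tau_x})]\le J_{x+h}(y)-\E_y[\psi(B_{\tau_x})-c(x+h,B_{\tau_x})]=o(|h|).
\]
By Fatou's lemma, the point $z=B_{\tau_x}$ satisfies $\PP_y$-a.s.
\begin{equation}\label{rigid}
\liminf_{s\downarrow0}u(x+se,z)/s=0\quad\hbox{for all $e$ in a countable dense set of directions}.
\end{equation}
This also holds $\PP_x$-a.s., since $\tau_x>0$ and $B_t$ has a density for $t>0$.

Let $z\in O\setminus\{x\}$ satisfy \eqref{rigid}, let $x_k\to x$, and let $\sigma_k$ attain $J_{x_k}(z)$. The dense set contains a twist direction $e$ at $(x,z)$. By \eqref{monotone}, $\kappa\limsup\E_z[\sigma_k]\le u(x+se,z)/s$ for all small $s$. Hence $\E_z[\sigma_k]\to0$. This is trivial if $z\in\partial O$.

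Take first $x_k=x$. An optimizer $\tau^*$ of \eqref{primal} attains $J_x(x)$ for $\mu$-a.e.\ $x$. So $\tau^*\ge\tau_x$, and the part of $\tau^*$ after $\tau_x$ attains $J_x(B_{\tau_x})$. This part must vanish, which proves uniqueness.

For general $x_k$, the strong Markov property gives $\E_y[(\tau_{x_k}-\tau_x)_+]\le\E_y[T_{x_k}(B_{\tau_x})]\to0$. Also $\liminf\tau_{x_k}\ge\tau_x$, because $u_{x_k}\to u_x$ uniformly and $u_x(B_t)$ is continuous. Thus $\tau_{x_k}\to\tau_x$ in $\PP_y$-probability for a.e.\ $y$. For large $k$ the sets $R_{x_k}$ avoid a fixed neighborhood of $x$, so stability follows by dominated convergence.
\end{proof}

The optimal plan is therefore $\pi(dx,dy)=\pi_x(dy)\mu(dx)$.

\section{A boundary Harnack principle at thick points}\label{sec:thick}

In this section we study the barrier near certain points, while $\phi$ is still only a measure. Set
\[
\bar\phi(y)=\inf\{a;\ \phi\le a\hbox{ near }y\},\qquad\Gamma_x=R_x\cap\overline{U_x}.
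\]
We call $y$ a Lebesgue point of $\phi$, with value $\phi(y)$, if $|\phi-\phi(y)|(V_r(y))=o(r^d)$. Almost every point of $O\setminus X$ is of this kind, and then $\phi(y)\le\bar\phi(y)$.

Suppose that $\ell(x_0,y_0)>\bar\phi(y_0)$. Then $\ell-\phi\ge\lambda>0$ near $(x_0,y_0)$. There, Lemma \ref{lem:max} gives
\begin{equation}\label{obstacle}
0\le\Delta u_x\le\ell-\phi,\qquad\Delta u_x=\ell-\phi\ \hbox{ on }U_x,\qquad\fint_{V_r(y)}u_x\ge\gamma_d\lambda r^2\ \hbox{ for }y\in\overline{U_x}.
\end{equation}
The Poisson--Jensen formula and the mean value inequality also give
\begin{equation}\label{growth}
u_x(y)=0\ \hbox{ and }\ |\phi|(V_s(y))\le Cs^d\ \hbox{ for }s\le2r\quad\Longrightarrow\quad\sup_{V_r(y)}u_x\le C'r^2.
\end{equation}

\begin{definition}
A pair $(x_0,y_0)\in X\times(O\setminus X)$ is thick if $y_0\in\Gamma_{x_0}$ is a Lebesgue point of $\phi$, if $\ell(x_0,y_0)>\bar\phi(y_0)$, and if $R_{x_0}$ has positive upper density at $y_0$.
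\end{definition}

We fix a thick pair for the rest of this section, and put $b=\ell(x_0,y_0)-\phi(y_0)>0$.

\begin{proposition}\label{prop:flat}
Let $r_k\to0$ and $(x_k,y_k)\to(x_0,y_0)$, with $y_k\in\Gamma_{x_k}$. Assume that either
\begin{itemize}
\item[(I)] $(x_k,y_k)=(x_0,y_0)$ for all $k$, or
\item[(II)] near $y_0$, $\phi$ is a bounded function that is continuous at $y_0$.
\end{itemize}
Then, along a subsequence, there is a unit vector $n$ such that
\[
u_k(z):=r_k^{-2}u(x_k,y_k+r_kz)\longrightarrow\tfrac b2(z\cdot n)_+^2\quad\hbox{in }L^1_{\rm loc}(\R^d).
\]
Every compact subset of $\{z\cdot n<0\}$ lies in $\{u_k=0\}$ for large $k$. In case (II) the convergence is locally uniform.
\end{proposition}

We use Caffarelli's theorem in the following form \cite{Caf77,Caf98}. Let $w\ge0$ solve $\Delta w=b\,\mathbf 1_{\{w>0\}}$ in $\R^d$, with $0\in\partial\{w>0\}$. Then $\{w=0\}$ is convex. Suppose that this set fills at least a fraction $\theta>0$ of $V_1$. Then, as $s\to0$, the function $s^{-2}w(s\,\cdot)$ converges locally uniformly to some $\frac b2(z\cdot n)_+^2$, and the fraction of $V_s$ filled by $\{w=0\}$ tends to $1/2$. Both rates depend only on $d$, $b$ and $\theta$.

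\begin{proof}
{\bf Step 1: compactness.} In both cases, $|\phi-\phi(y_0)|(V_s(y_k))=o(s^d)$ uniformly for $s\le Ar_k$, for each fixed $A$. By \eqref{obstacle} and \eqref{growth}, a subsequence of $u_k$ converges in $L^1_{\rm loc}$ to some $w$ with $0\le w\le C|z|^2$ and $0\le\Delta w\le b$. In case (II) the Laplacians are bounded, so the convergence is locally uniform.

On a compact subset of $\{w>0\}$ the measure of $\{u_k=0\}$ tends to zero. Hence \eqref{obstacle} gives $\Delta w=b\,\mathbf 1_{\{w>0\}}$, and also $0\in\partial\{w>0\}$. By Lemma \ref{lem:max}(2), $u_k$ eventually vanishes on each compact subset of the interior of $\{w=0\}$. The boundary of a convex set is null, so $\mathbf 1_{\{u_k=0\}}\to\mathbf 1_{\{w=0\}}$ in $L^1_{\rm loc}$.

{\bf Step 2: thickness persists.} Let $\vartheta(x,y,r)$ be the fraction of $V_r(y)$ filled by $R_x$, and let $0<\theta\le1/4$. By Step 1 and Caffarelli's theorem, there is $\eta\in(0,1)$ such that
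\[
\vartheta(x,y,r)\ge\theta\quad\Longrightarrow\quad\vartheta(x,y,\eta r)\ge\theta
\]
for all triples allowed in the case at hand that are close enough to $(x_0,y_0,0)$.

In case (I), thickness provides a $\theta$ and arbitrarily small $r_1$ with $\vartheta(x_0,y_0,r_1)\ge\theta$. By iteration, $\vartheta\ge\eta^d\theta$ at all smaller radii. Thus $\{w=0\}$ fills a fixed fraction of every ball $V_A$. Apply Caffarelli's theorem to $A^{-2}w(A\,\cdot)$ with $s=1/A$, and let $A\to\infty$. This shows that $w=\frac b2(z\cdot n)_+^2$ for some $n$.

In case (II), case (I) gives arbitrarily small $r_1$ for which $u_{x_0}$ vanishes on a ball of radius $r_1/3$ inside $V_{r_1}(y_0)$. By Lemma \ref{lem:max}(2), $u_x$ vanishes on the concentric ball of radius $r_1/12$ when $x$ is near $x_0$. So $\vartheta(x,y,r_1)\ge12^{-d}$ near $(x_0,y_0)$, and we conclude as before.
\end{proof}

Now let $e$ be a twist direction at $(x_0,y_0)$, and put $M(r)=\sup_{V_r(y_0)}q_{x_0}$.

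\begin{proposition}\label{prop:harnack}
\begin{enumerate}
\item We have $r^2/M(r)\to0$ as $r\to0$. Along any sequence as in case (I) with limiting normal $n$, the functions $q_{x_0}(y_0+r_kz)/M(r_k)$ are locally uniformly bounded and converge in $L^1_{\rm loc}$ to $(z\cdot n)_+$.
\item If $x_0$ is stable, there are $\rho\ge0$ and $\xi\in\R^d$ such that, for every $\eps>0$,
\[
|G_x(y)-\rho\,q_x(y)|+|v_x(y)-\xi\,q_x(y)|\le\eps\,q_x(y)\qquad\hbox{for all $(x,y)$ near }(x_0,y_0).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: passing to the limit.} Take a sequence as in case (I). Let $W_k$ be uniformly bounded on $V_A$ and zero on $\{u_k=0\}$. Suppose that $\Delta W_k=h_k$ in $\{u_k>0\}$, where $h_k$ converges uniformly to a constant $h$. By Lemma \ref{lem:max}(1), a subsequence converges in $L^1_{\rm loc}(V_A)$. The limit $W$ vanishes on $\{z\cdot n<0\}$ and satisfies $\Delta|W|\ge-|h|$. Comparison on half-balls then gives $|W|\le C(z\cdot n)_+$ locally.

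We claim that $\Delta W=h$ in $V_A\cap\{z\cdot n>0\}$. Take balls $D\Subset D'$ compactly contained in this set, and let $p_k$ be the Green potential in $D'$ of $(\Delta u_k-b)_+$. The mass of this measure tends to zero, so $p_k\to0$ in $L^1$. The function $u_k+p_k$ has Laplacian between $0$ and $b$, and therefore converges uniformly on $\overline D$ to $\frac b2(z\cdot n)^2$. Hence $p_k\ge\gamma$ on $\{u_k=0\}\cap\overline D$.

Since $p_k$ is superharmonic, Brownian motion from $z\in D$ meets $\{u_k=0\}$ before leaving $D$ with probability at most $p_k(z)/\gamma$. Consequently
\[
W_k(z)=\E_z\Big[W_k(B_{\tau_D})-\int_0^{\tau_D}h_k(B_t)\,dt\Big]+O(p_k(z)),
\]
and the claim follows. In particular $W$ is continuous. If $W_k\ge0$, Lemma \ref{lem:max}(1) also gives $\sup_{V_s}W_k\to\sup_{V_s}W$ for $s<A$.

{\bf Step 2: doubling.} Let $\sigma$ be the exit time of a fixed small ball around $y_0$. For $y$ near $y_0$,
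\[
u_{x_0}(y)\le C\,\PP_y(\sigma<\tau_{x_0})\le CT_{x_0}(y).
\]
So $M(r)\ge\gamma r^2$, by \eqref{comparable} and \eqref{obstacle}. Call $r$ doubling if $M(r)\le8M(r/2)$. The lower bound implies that there are arbitrarily small doubling radii.

Along any sequence of doubling radii tending to zero, apply Step 1 on $V_1$ to $q_k=q_{x_0}(y_0+r_k\,\cdot)/M(r_k)$. Here $h=-\beta$, where
\[
\beta=|\partial_e\ell(x_0,y_0)|\lim_k r_k^2/M(r_k)\in[0,C].
\]
The limit $q$ satisfies $0\le q\le1$ and $\sup_{V_{1/2}}q\ge1/8$. Hopf's lemma and boundary Schauder estimates give $q=\Theta(z\cdot n)_++O(|z|^2)$ with $\Theta\ge\gamma$. The constants do not depend on the sequence.

Hence there is $\eta\in(0,1/2)$ such that, for every sufficiently small doubling radius $r$, the radius $\eta r$ is doubling and $M(\eta r)\ge\gamma\eta M(r)/2$. Iterating, we get $M(2r)\le CM(r)$ for all small $r$.

{\bf Step 3: proof of (1).} Step 1 now applies on every $V_A$, along any sequence $r_k\to0$. The limit $q\ge0$ solves $\Delta q=-\beta$ in a half-space. The exit time from a half-space has infinite mean, so $\beta=0$, and therefore $r^2/M(r)\to0$. A nonnegative harmonic function in a half-space with zero boundary values is linear. Since $\sup_{V_1}q=1$, we obtain $q=(z\cdot n)_+$.

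{\bf Step 4: proof of (2).} Let $F_x$ be $G_x$ or a component of $v_x$. Fix a sequence as in (1), and write
\[
F_{x,k}=\frac{F_x(y_0+r_k\,\cdot)}{M(r_k)},\qquad q_{x,k}=\frac{q_x(y_0+r_k\,\cdot)}{M(r_k)},\qquad u_{x,k}=\frac{u_x(y_0+r_k\,\cdot)}{r_k^2}.
\]
By Step 1 and \eqref{comparable}, a subsequence of $F_{x_0,k}$ converges to a function that is harmonic in the half-space and bounded by $C(z\cdot n)_+$. By odd reflection and Liouville's theorem, it equals $\rho(z\cdot n)_+$ for some $\rho$. Consider
\[
W^\pm_{x,k}=\pm(F_{x,k}-\rho\,q_{x,k})-\eps\,q_{x,k}+\frac\eps b\,u_{x,k}.
\]
These functions vanish on $\{u_{x,k}=0\}$. For large $k$ and all $x$ near $x_0$, they satisfy $\Delta W^\pm_{x,k}\ge\eps\lambda/(2b)$ in $\{u_{x,k}>0\}\cap V_1$. Moreover, in $L^1(V_1)$,
\[
W^\pm_{x_0,k}\longrightarrow-\eps(z\cdot n)_++\tfrac\eps2(z\cdot n)_+^2\le0.
\]
Fix $k$ so large that $\fint_{V_1}(W^\pm_{x_0,k})_+<\gamma_d\eps\lambda/(2b)$. By stability, the same inequality holds for $x$ near $x_0$. Lemma \ref{lem:max}(2) then gives $W^\pm_{x,k}\le0$ in $V_{1/4}$. Thus $|F_x-\rho q_x|\le\eps q_x$ in $V_{r_k/4}(y_0)$.
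\end{proof}

\section{Partial regularity of the dual potential}\label{sec:potential}

We come to the first of our two main results. Recall that $\Sigma_y$ is the boundary of $\{x;\ u(x,y)>0\}$, and put
\[
K(x,y)=\lim_{U_x\ni z\to y}\frac{G_x(z)}{|v_x(z)|}.
\]

\begin{theorem}\label{thm:potential}
Assume {\rm(A1)}, {\rm(A2)} and {\rm(UT)}. There is an open set $\Omega\subset O\setminus X$, with $\nu(\Omega)=1$, such that $\Delta\psi\in L^\infty_{\rm loc}(\Omega)$. In particular $\psi\in W^{2,p}_{\rm loc}(\Omega)\cap C^{1,\alpha}_{\rm loc}(\Omega)$ for all $p<\infty$ and $\alpha<1$.

A representative of $\Delta\psi$ is continuous at $\nu$-a.e.\ point, and \eqref{jacobian} holds for $\nu$-a.e.\ $y$. The limit $K$ exists at $\HH^{d-1}$-a.e.\ point of $\Sigma_y$ where the other factors in \eqref{jacobian} are positive.
\end{theorem}

The proof requires three lemmas. The first is needed because a bounded superharmonic function can be discontinuous on a set of positive measure.

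\begin{lemma}\label{lem:cont}
The function $\psi$ is continuous at $\nu$-a.e.\ point.
\end{lemma}

\begin{proof}
For a rational ball $V$, put $\bar G_V=\int_VG_x\,\mu(dx)$. On $O\setminus X$ we have $0\le\Delta\bar G_V=\pi(V\times\cdot)\le g$. So $\bar G_V$ has a continuous representative in $W^{2,p}_{\rm loc}$, and its Laplacian vanishes a.e.\ on its zero set. Consequently, $\pi$-a.e.\ $(x_0,y_0)$ satisfies $\bar G_V(y_0)>0$ for every rational ball $V\ni x_0$. It also satisfies $u(x_0,y_0)=0$.

Let $e$ be a twist direction at such a pair, and let $x_1=x_0+se$ with $s>0$ small. Choose $V\ni x_0$ of diameter much smaller than $s$. For $x\in V$, the vector $x_1-x$ points in a twist direction. So \eqref{monotone} and \eqref{taylor} give $u_{x_1}\ge\gamma s\,G_x$ near $y_0$.

Integrating over $V$, we see that $u_{x_1}$ is bounded below by a positive constant a.e.\ near $y_0$. The same holds everywhere near $y_0$, since $u_{x_1}$ is the limit of its averages. Thus $J_{x_1}$ is harmonic near $y_0$, and
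\[
\limsup_{y\to y_0}\psi(y)\le J_{x_1}(y_0)+c(x_1,y_0)=\psi(y_0)+u(x_1,y_0)\le\psi(y_0)+Cs.
\]
Let $s\to0$, and recall that $\psi$ is lower semicontinuous.
\end{proof}

We next cut $\mu$ into segments. Each point of $O\setminus X$ has a ball $V_*$ around it with the following property. The set $X$ is covered by the interiors of finitely many closed cubes $Q_i\subset O\setminus\overline{V_*}$, and \eqref{UT} holds on $Q_i\times V_*$ for a direction $e_i$ parallel to an edge of $Q_i$. It suffices to prove the theorem in $V_*$. We may assume that $\phi$ is bounded above there.

Use a continuous partition of unity to write $f=\sum f_i$, with $f_i$ supported in the interior of $Q_i$. Let $\mathcal L$ be the disjoint union over $i$ of the families of segments
\[
L=\{x(t)=x(0)+te_i;\ 0\le t\le l\}
\]
that cross $Q_i$. Give $\mathcal L$ the finite measure $dL$ defined by the area of the faces. For a fixed $L$ we write $e=e_i$, $u_t=u_{x(t)}$, $\ell_t=\ell(x(t),\cdot)$, and so on. On $V_*$,
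\begin{equation}\label{slices}
\nu=\int_{\mathcal L}\nu_L\,dL,\qquad\nu_L=\int_0^lf_i(x(t))\,\pi_t\,dt.
\end{equation}
On $V_*$, the function $u_t$ is nondecreasing in $t$, and $\ell_t$ is strictly decreasing. Define
\[
t_L(y)=\inf\{t;\ u_t(y)>0\}\wedge l.
\]

Put $\omega_t=\Delta q_t-\partial_e\ell_t$. This is a nonnegative measure on $V_*$, by Lemma \ref{lem:max}(1). Since $\partial_tu_t=q_t$ for a.e.\ $t$,
\begin{equation}\label{sweep}
\int_{t_1}^{t_2}\omega_t\,dt=m_{t_1}-m_{t_2}.
\end{equation}
Let $\alpha\ge0$. Applying Lemma \ref{lem:max}(1) to $\pm(\alpha q_t-G_t)$ gives, on any open subset of $V_*$,
\begin{equation}\label{compare}
G_t\le\alpha q_t\ \Longrightarrow\ \pi_t\le\alpha\,\omega_t,\qquad\qquad G_t\ge\alpha q_t\ \Longrightarrow\ \pi_t\ge\alpha(\omega_t-C).
\end{equation}
By \eqref{comparable}, the first alternative always holds with $\alpha=C$. Together with \eqref{sweep} and \eqref{mbound}, this yields
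\begin{equation}\label{crude}
\int_{t_1}^l\pi_t\,dt\le C\,m_{t_1},\qquad0\le\nu_L\le C(1+|\phi|),
\end{equation}
with $C$ independent of $L$.

\begin{lemma}\label{lem:good}
For a.e.\ $(L,y_0)\in\mathcal L\times(Y\cap V_*)$, the point $y_0$ is a Lebesgue point of $\phi$, and the following hold with $t_0=t_L(y_0)$ and $x_0=x(t_0)$.
\begin{enumerate}
\item If $t>t_0$, then $u_t>0$ near $y_0$.
\item If $t<t_0$ and $\ell_t(y_0)>\bar\phi(y_0)$, then $u_t=0$ near $y_0$.
\item If $0<t_0<l$ and $\ell_{t_0}(y_0)>\bar\phi(y_0)$, then $f$ is continuous at $x_0$. If in addition $f(x_0)>0$, then $x_0$ is stable and $(x_0,y_0)$ is thick.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fubini's theorem it is enough to argue for a.e.\ fixed $L$. By Lemma \ref{lem:cont}, each $u_t$ is lower semicontinuous at $y_0$, for all $y_0\in Y$ outside a null set. This gives (1).

For (2), take a Lebesgue point $y_0$ at which $t_L$ is approximately continuous. Then $U_{x(t)}\cap V_*\subset\{t_L\le t\}$ has density zero at $y_0$. With \eqref{growth}, this gives $\fint_{V_r(y_0)}u_t=o(r^2)$. Lemma \ref{lem:max}(2) shows that $u_t$ vanishes near $y_0$.

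For (3), we first show that $t_0$ avoids any given null set of times, for a.e.\ $y_0$ satisfying the hypothesis. Such a $y_0$ lies in a rational ball $V\Subset V_*$, and $t_0$ in a rational open interval $I$, such that $\ell_t-\phi\ge\lambda>0$ on $V$ for $t\in I$. Let $t_1<t_2$ be in $I$. By (1) and (2), a.e.\ point of $V\cap Y\cap\{t_1<t_L<t_2\}$ has a neighborhood on which $m_{t_1}-m_{t_2}=\ell_{t_1}-\phi\ge\lambda$.

The measure $m_{t_1}-m_{t_2}$ is nonnegative, and it is the Laplacian of a function of size $O(t_2-t_1)$. Hence
\[
\lambda\,\big|V\cap Y\cap\{t_1<t_L<t_2\}\big|\le(m_{t_1}-m_{t_2})(V)\le C(t_2-t_1).
\]
This proves the assertion about null sets. The claims on continuity and stability now follow from (A1) and Theorem \ref{thm:unique}.

For $t$ slightly larger than $t_0$, we have $\fint_{V_r(y_0)}u_t\ge\gamma_d\lambda r^2$ by \eqref{obstacle}. Letting $t\downarrow t_0$ shows that $y_0\in\Gamma_{x_0}$.

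Finally, $R_{x_0}\cap V_*=\{t_L\ge t_L(y_0)\}$, and we claim that this set has positive upper density at a.e.\ $y_0$. Suppose not. By the theorems of Egorov and Lusin, there is a compact set $E$ of positive measure on which $t_L$ is continuous, and an $r_0>0$, such that
\[
\big|\{t_L\ge t_L(y)\}\cap V_{2r}(y)\big|<\tfrac12|V_r|\qquad(y\in E,\ r<r_0).
\]
Choose a closed ball of radius $r<r_0$ that is more than half filled by $E$. Let $y$ minimize $t_L$ on the part of $E$ in this ball. The displayed inequality fails at $y$.
\end{proof}

Call $(L,y_0)$ {\it good} if the conclusions of Lemma \ref{lem:good} hold. For a good pair, set
\[
k_L=f_i(x_0)\,\rho\qquad\hbox{if }f_i(x_0)>0\hbox{ and }\ell(x_0,y_0)>\bar\phi(y_0),
\]
with $\rho$ given by Proposition \ref{prop:harnack}(2). Set $k_L=0$ otherwise. By \eqref{comparable}, $0\le k_L\le C$. We also put $\ell_L=\ell(x_0,y_0)$ and $a=\bar\phi(y_0)$.

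\begin{lemma}\label{lem:line}
Let $(L,y_0)$ be good. For every $\eps>0$, in some neighborhood of $y_0$,
\begin{equation}\label{line}
-\eps(1+|\phi|)\le\nu_L-k_L(\ell_L-\phi)\le\eps(1+|\phi|)+C(a+\eps-\phi),
\end{equation}
where $C$ does not depend on $L$ or $\eps$.
\end{lemma}

\begin{proof}
We work in a neighborhood where $\phi\le a+\eps$ and $|\ell_t-\ell_t(y_0)|\le\eps$ for all $t$. Note that $\pi_t$ vanishes on any open set where $u_t>0$ everywhere, or $u_t=0$ everywhere.

{\bf Case $\ell_L\le a$.} If $\ell_0(y_0)\le a+\eps$, let $t_1=0$. Otherwise, let $t_1<t_0$ satisfy $\ell_{t_1}(y_0)=a+\eps$. By Lemma \ref{lem:good}(2) and monotonicity, the times $t<t_1$ do not contribute to $\nu_L$ near $y_0$. So \eqref{crude} and \eqref{mbound} give
\[
0\le\nu_L\le C\,m_{t_1}\le C(a+2\eps-\phi).
\]

{\bf Case $\ell_L>a$.} Fix a small $\delta>0$. By Lemma \ref{lem:good}(1) and (2), only times in $I=[t_0-\delta,t_0+\delta]$ contribute to $\nu_L$ near $y_0$. The function $f_i$ is continuous at $x_0$; this is also true when $t_0\in\{0,l\}$, since $f_i$ vanishes near the endpoints. If $f_i(x_0)=0$, the claim follows from \eqref{crude}.

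Otherwise, Proposition \ref{prop:harnack}(2) and \eqref{compare} give, for $t\in I$ and near $y_0$,
\[
(\rho-\eps)_+(\omega_t-C)\le\pi_t\le(\rho+\eps)\,\omega_t.
\]
Near $y_0$ we also have $u_{t_0-\delta}=0$ and $u_{t_0+\delta}>0$. Therefore \eqref{sweep} reads
\[
\int_I\omega_t\,dt=\ell_{t_0-\delta}-\phi.
\]
Integrating against $f_i(x(t))\,dt$, with $\delta$ small, we obtain $|\nu_L-k_L(\ell_L-\phi)|\le C\eps(1+|\phi|)$.

In each case \eqref{line} follows after replacing $\eps$ by a smaller number.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:potential}]
Fix $y_0\in Y\cap V_*$ such that $(L,y_0)$ is good for a.e.\ $L$. Almost every point of $Y\cap V_*$ has this property. Put
\[
A=\int k_L\,dL,\qquad A'=\int k_L\ell_L\,dL.
\]
For fixed $\eps$, the measure of the set of $L$ for which \eqref{line} fails in $V_r(y_0)$ tends to zero with $r$. For those $L$ we use \eqref{crude}. Integrating as in \eqref{slices}, we find that for every $\eps>0$, in some neighborhood of $y_0$,
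\begin{equation}\label{total}
-\eps(1+|\phi|)\le g-(A'-A\phi)\le\eps(1+|\phi|)+C(a+\eps-\phi).
\end{equation}

The singular part of $\phi$ is nonpositive, so $a$ is the essential upper limit at $y_0$ of the density of $\phi$. Take absolutely continuous parts in the second inequality of \eqref{total}, and evaluate along points tending to $y_0$ at which this density tends to $a$. Since $g$ is continuous at $y_0$, letting $\eps\to0$ gives
\begin{equation}\label{upper}
0<g(y_0)\le A'-Aa.
\end{equation}
If $A$ were zero, then $A'$ would be zero too. Hence $A>0$.

Now use the first inequality of \eqref{total}, with $\eps<A/2$. It shows that, near $y_0$, the measure $\phi$ has no singular part and is bounded below. Letting $\eps\to0$ and using \eqref{upper}, we get
\[
\operatorname*{ess\,lim\,inf}_{y\to y_0}\phi(y)\ge\frac{A'-g(y_0)}A\ge a.
\]
So $\phi$ is a bounded function near $y_0$, and its essential limit at $y_0$ is $a=\phi(y_0)$. The representative defined by upper limits of averages is therefore continuous at $y_0$. We let $\Omega$ be the set of points of $O\setminus X$ near which $\phi$ is a bounded function. The regularity of $\psi$ in $\Omega$ follows from the Calder\'on--Zygmund estimates.

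We have also shown that
\begin{equation}\label{chart}
g(y_0)=\int_{\mathcal L}k_L\big(\ell_L-\phi(y_0)\big)\,dL.
\end{equation}
It remains to put this in the form \eqref{jacobian}. By \eqref{monotone}, the function $u(\cdot,y_0)$ is nondecreasing in $Q_i$ along a cone of directions around $e_i$. So, in the interior of $Q_i$, the set $\Sigma_{y_0}$ is the locally Lipschitz graph $L\mapsto x(t_L(y_0))$. Let $N$ be its unit normal, pointing toward $\{u(\cdot,y_0)>0\}$.

Consider a good $L$ with $f_i(x_0)>0$ and $\ell_L>\phi(y_0)$, and suppose that $N$ exists at $x_0$. Proposition \ref{prop:harnack}(2) gives $\xi\cdot e_i=1$ and $K(x_0,y_0)=\rho/|\xi|$. It also shows that $u(\cdot,y_0)$ is nondecreasing near $x_0$ in every direction $e'$ with $e'\cdot\xi>0$. Hence $N=\xi/|\xi|$, and
\[
\rho\,dL=\rho\,(e_i\cdot N)\,d\HH^{d-1}=K\,d\HH^{d-1}.
\]
Summing over $i$ turns \eqref{chart} into \eqref{jacobian}.
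\end{proof}

\section{Regularity of the barrier: optimal stopping on a hypersurface}\label{sec:barrier}

We can now describe the set on which the particles stop.

\begin{theorem}\label{thm:barrier}
Assume {\rm(A1)}, {\rm(A2)} and {\rm(UT)}.
\begin{enumerate}
\item For $\pi$-a.e.\ $(x_0,y_0)$ and every $\delta>0$, there is $r_0>0$ with the following property. If $x\in V_{r_0}(x_0)$, $y\in\partial U_x\cap V_{r_0}(y_0)$ and $r<r_0$, then for some unit vector $n$,
\[
y+\{z\in V_r;\ z\cdot n>\delta r\}\subset U_x,\qquad y+\{z\in V_r;\ z\cdot n<-\delta r\}\subset R_x.
\]
\item For $\pi$-a.e.\ $(x,y)$, the number $b=\Delta_yc(x,y)-\Delta\psi(y)$ is positive, and there is a unit vector $n$ such that
\[
u(x,y+z)=\tfrac b2(z\cdot n)_+^2+o(|z|^2)\qquad\hbox{as }z\to0.
\]
\item For $\mu$-a.e.\ $x$, the measure $\pi_x$ is carried by countably many Lipschitz graphs of dimension $d-1$, and $\pi_x\ll\HH^{d-1}$.
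\end{enumerate}
\end{theorem}

By Reifenberg's theorem \cite{Reif}, part (1) implies that, near $y_0$ and for all $x$ near $x_0$, the set $\partial U_x$ is a bi-H\"older image of a $(d-1)$-dimensional disc. The exponent can be taken as close to one as we wish.

Call $(x,y)$ {\it regular} if it is thick, if $x$ is stable, if $\phi$ is bounded near $y$ and continuous at $y$, and if the constant $\rho$ of Proposition \ref{prop:harnack}(2) is positive.

\begin{lemma}\label{lem:regular}
The plan $\pi$ is concentrated on regular pairs.
\end{lemma}

\begin{proof}
We use the decomposition \eqref{slices}. For a.e.\ $L$, the measure $\nu_L$ is carried by $Y\cap\Omega$, and it is absolutely continuous there by \eqref{crude}. So, for $\nu_L$-a.e.\ $y$, the pair $(L,y)$ is good and $\phi$ is continuous at $y$.

If $k_L=0$ at such a $y$, then \eqref{line} shows that the density of $\nu_L$ has essential limit zero at $y$. Hence $k_L>0$ for $\nu_L$-a.e.\ $y$, and then $(x(t_L(y)),y)$ is regular. For such a $y$, Lemma \ref{lem:good}(1) and (2) give $y\notin\supp\pi_t$ whenever $t\ne t_L(y)$. Since $\pi$-a.e.\ $(x,y)$ satisfies $y\in\supp\pi_x$, the lemma follows.
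\end{proof}

Near a regular pair, $u_x$ has bounded Laplacian by \eqref{obstacle}. So, locally, $U_x$ is open and $\partial U_x=\Gamma_x$. Theorem \ref{thm:barrier}(1) therefore holds at every regular pair, by case (II) of Proposition \ref{prop:flat}.

For the other two parts we must show that the approximating planes do not keep rotating as $r\to0$. We do this by studying the matrix $H=D^2J_x$, whose entries are harmonic in the interior of $U_x$.

For a rational ball $D\Subset\Omega$, let $\mathcal M_D$ be the Hardy--Littlewood maximal function of $|D^2\psi|\mathbf 1_D$. It belongs to $L^2(\R^d)$, and hence to $L^1(\nu)$. Also, $\psi$ has a second order Taylor expansion at a.e.\ point of $\Omega$, because $\psi\in W^{2,p}_{\rm loc}$ with $p>d$. Thus $\mu$-a.e.\ $x$ has the following properties:
\begin{itemize}
\item $x\in U_x$, and $\mathcal M_D\in L^1(\pi_x)$ for all $D$;
\item for $\pi_x$-a.e.\ $y$, the pair $(x,y)$ is regular and $\psi$ has a second order expansion at $y$.
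\end{itemize}
Fix such an $x$. Let $V$ be a small ball centered at a point $y_*$ for which $(x,y_*)$ is regular. We take it so small that the concentric ball $8V$ lies in some $D$, that $\Delta u_x$ is bounded on $8V$, and that part (1) holds in $8V$ with $\delta=1/10$. Countably many such balls carry $\pi_x$.

\begin{lemma}\label{lem:martingale}
On the event $\{B_{\tau_x}\in V\}$, the matrix $H(B_t)$ converges $\PP_x$-a.s.\ as $t\uparrow\tau_x$.
\end{lemma}

\begin{proof}
Let $z\in U_x\cap V$ and $r=\operatorname{dist}(z,R_x)$. By \eqref{growth}, $u_x\le Cr^2$ on $V_r(z)$. On this ball, $J_x=u_x+\psi-c(x,\cdot)$ is harmonic. Interior estimates and Poincar\'e's inequality give
\[
|H(z)|\le C+C\fint_{V_r(z)}|D^2\psi|\le C+C\mathcal M_D(y)\qquad\hbox{for all }y\in V_{2r}(z).
\]
By flatness, $R_x\cap V_{2r}(z)$ contains a ball of radius $r/4$. So $\PP_z(B_{\tau_x}\in V_{2r}(z))\ge\gamma$, and therefore
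\[
|H(z)|\le C+C\,\E_z[\mathcal M_D(B_{\tau_x})].
\]
Evaluated at $z=B_t$, $t<\tau_x$, the last expectation is the martingale of an integrable random variable. It is thus bounded along almost every path.

On our event, the path stays in $U_x\cap V$ from some rational time until $\tau_x$. On that interval $H(B_t)$ is a continuous local martingale with bounded paths, and so it converges.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:barrier}]
It remains to prove (2) and (3).

{\bf Step 1: uniqueness of the normal.} Let $y\in V$ be such that $(x,y)$ is regular and $\psi$ has a second order expansion at $y$. If the blow-up along $r_k\to0$ has normal $n$, then
\begin{equation}\label{hessian}
H(y+r_kz)\longrightarrow b\,n\otimes n+D^2\big(\psi-c(x,\cdot)\big)(y)\qquad\hbox{locally uniformly in }\{z\cdot n>0\}.
\end{equation}
Fix indices $i,j$ and rationals $\alpha<\alpha'$. Let $E$ be the set of those $y$ for which the $(i,j)$ entry of the limit in \eqref{hessian} is below $\alpha$ along one sequence and above $\alpha'$ along another. We show that $\pi_x(E)=0$.

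Suppose not. By Lemma \ref{lem:martingale}, on $\{B_{\tau_x}\in E\}$ the limit of $H_{ij}(B_t)$ exists, and it is either above $\alpha$ or below $\alpha'$. The two cases are symmetric, so assume that the first has positive probability. Put
\[
S=\{z\in U_x\cap V;\ H_{ij}(z)>\alpha\}.
\]
For a rational $s>0$, consider the paths from $x$ with $s<\tau_x$ and $B_s\in S$, and follow them from time $s$ until they leave $S$. Let $G'$ be their occupation density and $\pi'$ their exit measure. For a suitable $s$ we have $\pi'(E)>0$. Moreover,
\[
0\le G'\le G_x,\qquad G'=0\hbox{ off }S,\qquad\pi'\le\pi_x\hbox{ on }R_x,\qquad\Delta G'=\pi'-p,
\]
where $p$ is bounded by the heat kernel at time $s$.

By the Besicovitch differentiation theorem, there are $y\in E$ and $\theta>0$ such that
\[
|\pi'-\theta\pi_x|(V_r(y))=o\big(\pi_x(V_r(y))\big).
\]
Choose $r_k\to0$ along which the $(i,j)$ entry in \eqref{hessian} is below $\alpha$. With $M$ as in Proposition \ref{prop:harnack} for the pair $(x,y)$, set
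\[
W_k=\frac{(G'-\theta G_x)(y+r_k\,\cdot)}{M(r_k)}.
\]
By that proposition, the $W_k$ are locally uniformly bounded, and $r_k^2/M(r_k)\to0$. Since $\pi_x=\Delta G_x$, we also have $\pi_x(V_{Ar_k}(y))\le C_Ar_k^{d-2}M(r_k)$ for each $A$. Hence $\Delta W_k\to0$ locally in total variation.

A subsequence of $W_k$ therefore converges in $L^1_{\rm loc}$ to an entire harmonic function. This function vanishes on $\{z\cdot n<0\}$, so it is identically zero. On the other hand, \eqref{hessian} shows that $G'(y+r_k\,\cdot)$ eventually vanishes on each compact subset of $\{z\cdot n>0\}$. On that half-space the limit is thus $-\theta\rho\,(z\cdot n)$, with $\rho>0$. This is a contradiction.

So, for $\pi_x$-a.e.\ $y$, the matrix $n\otimes n$ is the same for all blow-ups. The rescalings of $u_x$ depend continuously on $r$, so their set of limits is connected. Hence $n$ itself is unique, and (2) follows.

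{\bf Step 2: rectifiability.} For a unit vector $n_0$, let $\Lambda=\{z;\ z\cdot n_0>|z|/2\}$. By Step 1 and Proposition \ref{prop:flat}, $\pi_x$ is carried by countably many sets $E\subset\Gamma_x$ of the following kind. There are $n_0$ and $r>2\operatorname{diam}E$ such that, for all $y\in E$,
\[
y+(\Lambda\cap V_r)\subset U_x,\qquad y-(\Lambda\cap V_r)\subset R_x.
\]
The set $\bigcup_{y\in E}(y-\Lambda)$ is the open subgraph of a Lipschitz function. By the first inclusion, $E$ lies on the graph. By the second, the part of $U_x$ near $E$ lies in the open epigraph.

Let $F\subset E$ be $\HH^{d-1}$-null. A path that stops in $F$ stays in the epigraph from some rational time until it leaves it through $F$. By Dahlberg's theorem \cite{Dahlberg}, the harmonic measure of a Lipschitz domain is absolutely continuous with respect to $\HH^{d-1}$. Such paths therefore have probability zero, and $\pi_x(F)=0$. This proves (3).
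\end{proof}

\section{The case of the distance function}\label{sec:distance}

We finally apply the preceding results to $c(x,y)=\pm|x-y|$.

\begin{theorem}\label{thm:distance}
Let $d\ge2$, and let $\mu\prec_{SH}\nu$ be distinct probability measures with continuous, compactly supported densities $f$ and $g$.
\begin{enumerate}
\item For $c(x,y)=|x-y|$, the optimal plan leaves the mass $f\wedge g$ in place. Theorems \ref{thm:unique}, \ref{thm:potential} and \ref{thm:barrier} apply to the rest of the plan, whose normalized marginals are proportional to $(f-g)_+$ and $(g-f)_+$.
\item For $c(x,y)=-|x-y|$, the same theorems apply to $\mu$ and $\nu$, provided that their supports are disjoint.
\end{enumerate}
\end{theorem}

\begin{proof}
We first check (UT) for $c=|x-y|$. Let $x\ne y$, let $e=(x-y)/|x-y|$, and let $P$ be the orthogonal projection onto $e^\perp$. For $z\in\overline O\setminus\{x\}$, let $\vartheta$ be the angle between $x-z$ and $e$. Then
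\[
\partial_ec(x,y)-\partial_ec(x,z)=1-\cos\vartheta\ge\tfrac12\sin^2\vartheta\ge\frac{|P(z-y)|^2}{2(\operatorname{diam}O)^2}.
\]
Since $\E_y|P(B_\tau-y)|^2=2(d-1)\E_y[\tau]$, inequality \eqref{UT} holds at $(x,y)$ with $\kappa=(d-1)/(\operatorname{diam}O)^2$.

The first estimate in \eqref{taylor} does not use (UT). It shows that \eqref{UT} persists with constant $\kappa/2$ when $e$ is changed slightly. So a single direction works in a neighborhood of $(x,y)$. For $c=-|x-y|$, replace $e$ by $-e$. This proves (2).

For (1), every optimal stopping time stops the mass $f\wedge g$ at time zero \cite[Lemma 7.3]{GKP}. The remaining part is then optimal between the densities $(f-g)_+$ and $(g-f)_+$. After normalization these satisfy (A1). Since $|x-y|$ is Lipschitz and subharmonic in $y$, (A2) holds as well.
\end{proof}

\end{document}
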